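\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\K}{\mathbb K}\newcommand{\DD}{\mathbb D}
\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}\newcommand{\BB}{\mathbf B}
\newcommand{\ps}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Sk}{Sk}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Mult}{Mult}
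\DeclareMathOperator{\trace}{trace}

\begin{document}
\title{$\gl_N$ foams and skein positivity for closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $N$, we show that the quantum $\gl_N$ and $\mathfrak{sl}_N$ skein algebras of a closed oriented surface of genus at least two have a mapping class group invariant basis with positive structure constants. The basis consists of the indecomposable objects of a twisted foam category. We control these objects by a trace formula on a half-infinite cyclic cover of the surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The skein algebras of Przytycki \cite{Prz} and Turaev \cite{Tur} quantize rings of functions on character varieties of surfaces. For surfaces with holes, and groups of any rank, Fock and Goncharov \cite{FoG} predicted that such rings have canonical bases in which multiplication is positive. Thurston \cite{Thu} stated a precise version for the Kauffman bracket on every surface, closed or not, and proved it in the classical limit.

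In rank one the quantum problem is now solved. After the torus \cite{FrG} and the smallest punctured surfaces \cite{Bou}, Queffelec \cite{Q} proved that the Jones--Wenzl basis is positive on every surface but the torus, using the $\gl_2$ foam categories of \cite{QW}. Positivity of Thurston's bracelets is due to Mandel and Qin \cite{MQ} when there is boundary. For closed surfaces it was deduced from Queffelec's theorem by Arthamonov, Sarafannikov and Solovyev \cite{ASS}.

In higher rank, the known results come from cluster theory. Goncharov and Shen \cite{GS} attach quantum cluster varieties to punctured surfaces, and quantum theta functions are positive by Davison and Mandel \cite{DM}. Huang and Wang \cite{HW} have categorified the skein algebras of polygons. These methods need punctures or boundary. The rank one arguments do not extend either, because they start from an explicit basis of multicurves. To our knowledge, no positive basis was known for $N\geq3$ on any closed surface of genus at least two. We construct one for all of them.

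\begin{theorem}\label{thm:main}
Let $\Sigma$ be a closed oriented surface of genus at least two, and let $N\geq2$. The $\gl_N$ skein algebra $\Sk(\Sigma)$ has a $\Z[q^{\pm1}]$-basis $\BB$ such that:
\begin{enumerate}
\item the elements of $\BB$ are bar-invariant, and the mapping class group permutes them;
\item every web is an $\N[(-q)^{\pm1}]$-linear combination of elements of $\BB$;
\item the structure constants of $\BB$ lie in $\N[q^{\pm1}]$.
\end{enumerate}
\end{theorem}

The basis descends to the $\mathfrak{sl}_N$ skein algebra (Corollary \ref{cor:sl}). The analogous statement for surfaces with boundary is proved on the way.

From \cite{Q} we take the idea that positivity should come from a categorical statement: the superposition of two indecomposable objects is a \emph{linear complex}. For $N\geq3$ there is no explicit description of the indecomposable objects, and the first task is to prove a decomposition theorem for them. When the surface has boundary, we identify them with parabolic character sheaves (Section \ref{sec:boundary}). We know of no such model for a closed surface.

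We therefore cut $\Sigma$ along a nonseparating curve $\gamma$ and glue it back with a generic parameter $u$, as in the quantum trace of \cite{BPW}. The Grothendieck group is still the skein module. We show that the multiplicity of an indecomposable object in a web is the trace of that web on the canonical basis of one half of the infinite cyclic cover dual to $\gamma$ (Theorem \ref{thm:trace}). The reason is that the relevant intersection form is visibly nondegenerate at $u=0$. Since the cover is a union of surfaces with boundary, this formula transfers information to $\Sigma$. It gives the invariance of the basis, and linearity when one factor misses a curve.

In higher rank, a web may meet every curve. The last step is a descent, which reduces any factor to one that misses $\gamma$ by multiplying it with suitable simple closed curves.

We do not construct a monoidal structure on the homotopy category, and the proof does not need one.

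\section{Foams and superposition}

\subsection{Foam categories}
Webs are oriented trivalent graphs with labels in $\{1,\dots,N\}$ satisfying the flow condition. Let $S$ be a compact oriented surface and $s$ a sequence of oriented labeled points on $\partial S$. The module $\Sk(S;s)$ is spanned over $\Z[q^{\pm1}]$ by webs with boundary $s$, modulo the relations in disks that hold between the corresponding intertwiners of quantum $\gl_N$ \cite{CKM}. We put $v=-q$. A $1$-labeled trivial circle is worth $[N]_v$, and crossings are $R$-matrices. For $1$-labeled strands,
\begin{equation}\label{eq:skein}
\text{positive crossing}=B+q^{-1}\mathrm{id},\qquad \text{negative crossing}=B+q\,\mathrm{id},
\end{equation}
where $B$ is the merge-split web. The product is superposition. The bar involution fixes webs and inverts $q$.

Fix a large algebraically closed field $\K\supset\C$. Let $\cC(S;s)$ be the graded $\K$-linear category of webs and foams in $S\times[0,1]$, modulo isotopy and the local relations given by the non-equivariant Robert--Wagner evaluation \cite{RW,ETW}. We add direct sums, summands and shifts $X\langle j\rangle$, of class $v^j[X]$. Turning foams upside down is a duality that fixes webs; we call it \emph{reflection}. For a sequence $s$ with labels $k_i$, put
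\[ h(s)=\sum_i k_i(N-k_i). \]
In a disk, $\Hom(W,W')$ is the state space of the closed web formed by $W$ and $W'$, with its symmetric grading raised by $h(s)/2$.

Let $c$ be a simple closed curve or a system of disjoint arcs. Write $M(s,t)$ for the category of the surface cut along $c$, with $s$ and $t$ on the left and right copies of $c$. Write $A(s,t)$ for the category of a collar of $c$. Juxtaposition denotes gluing. Every $a\in A(t,s)$ has a biadjoint $a^*$, and
\begin{equation}\label{eq:adj}
\Hom^d(ax,y)\cong\Hom^{d-k}(x,a^*y),\qquad k=\tfrac12\bigl(h(t)-h(s)\bigr).
\end{equation}
Cutting foams along $c\times[0,1]$ gives the usual description of the glued category as a horizontal trace (compare \cite{QR2,HRW}). Its objects are summands of objects $\Tr(m)$ with $m\in M(s,s)$. Morphisms $\Tr(m)\to\Tr(m')$ are spanned by classes $[f]$ of maps $f\colon am\to m'a$, subject to
\begin{equation}\label{eq:trace}
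[\psi\circ(gm)]=u^{\deg g}\,[(m'g)\circ\psi]\qquad(g\colon a\to a',\ \psi\colon a'm\to m'a),
\end{equation}
with $u=1$. If $c$ separates, this reads
\begin{equation}\label{eq:coend}
\Hom(xy,x'y')=\int^{a}\Hom(x,x'a)\otimes\Hom(ay,y').
\end{equation}
In the same way, the glued skein module is the sum of those of the cut surface modulo the relations $am=ma$.

The category \emph{twisted} along a cooriented curve, with parameter $u\in\K^\times$, has the same definition, except that a local foam of degree $d$ is multiplied by $u^d$ when it moves across the curve. Gluing along that curve is then given by \eqref{eq:trace}. One can twist along several curves. The relations being homogeneous, the result depends up to equivalence only on a class in $H^1(S;\K^\times)$.

Self-dual indecomposable objects are called \emph{pure}. A Krull--Schmidt category is \emph{mixed} if every indecomposable object is a shift of a pure one, and pure objects satisfy
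\[ \Hom^{<0}(X,Y)=0,\qquad \Hom^0(X,Y)=\delta_{XY}\K. \]
The \emph{amplitude} of an object is the largest $|j|$ such that it has a summand $X\langle j\rangle$ with $X$ pure. Objects of amplitude zero are \emph{unshifted}. In a mixed category, the endomorphisms of a self-dual object of amplitude $d$ start exactly in degree $-2d$. A quotient of a mixed category is mixed.

\begin{lemma}\label{lem:upward}
In a rectangle with upward boundary conditions, the functor from singular Soergel bimodules to foams \cite{QR,ETW,KRW} is full and essentially surjective. Hence the foam category is mixed, and its Grothendieck group is the skein module.
\end{lemma}

\begin{proof}
Splitting and merging reduce both claims to $1$-labeled boundary points. By adjunction, fullness means that $\Hom(1,W)$, computed in Soergel bimodules, surjects onto the state space of the closure of the upward web $W$. In the horizontal trace of Soergel bimodules, $W$ is a summand of a sum of shifts of concentric circles \cite{QR2,GW}. So the state space is spanned by dotted cups followed by upward annular foams. Such a foam consists of parallel disks carrying a Soergel diagram, and this diagram is an element of $\Hom(1,W)$.

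In $K_0\otimes\Q(q)$ every web is a combination of $1$-labeled tangles, and hence of braids. So each of its indecomposable summands occurs in an upward web. Singular Soergel bimodules are mixed, and webs span their Grothendieck group \cite{Wil}. Finally, a combination of webs vanishes in $K_0$, or as an intertwiner, exactly when it pairs to zero with all webs.
\end{proof}

\subsection{Superposition}
A positive crossing with labels $a,b$ is sent to its Rickard complex. It lies in homological degrees $-\min(a,b)\leq i\leq0$, and the term of degree $i$ is a web shifted by $\langle i\rangle$. The first term has a single rung. All other terms pass through a pair of labels with smaller $h$, or vanish. A negative crossing is sent to the reflected complex. In the Koszul sign rule, we give parity $i+ab$ to the term of degree $i$. Let $W*W'$ be the complex of $W$ placed over $W'$. The case $N=2$ of the next theorem is contained in \cite{Q}.

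\begin{theorem}\label{thm:functor}
On any surface, twisted or not, $(W,W')\mapsto W*W'$ extends to an additive bifunctor with values in the homotopy category.
\end{theorem}

\begin{proof}
\emph{Step 1: upward diagrams.} We use the argument of \cite{LMRSW}. Over singular Soergel bimodules, a crossing is quasi-isomorphic to a permutation bimodule in degree zero. So an upward layered diagram in a disk is quasi-isomorphic to the tensor product of the bimodules of its layers. It is also homotopy equivalent to the disjoint union of its layers, composed with invertible complexes. Hence homotopy classes of maps between two such diagrams are bimodule maps, and there are none in nonzero homological degree. This gives canonical maps for upward isotopies and upward foams, satisfying all the relations among them.

These maps use the parity $i$. To pass to the parity $i+ab$, replace each edge by its $1$-labeled cable and tensor with the determinant line of the set of crossings. We trivialize this line on a new pair of crossings by ordering them upward.

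\emph{Step 2: isotopies.} A generic isotopy of a pair of webs is a sequence of tangencies and of passages of a vertex across an edge. A generic homotopy of isotopies involves distant commutations, cancellations of inverse moves, and three further events: a cubic tangency, a vertex passing over a vertex, and a tangency at a vertex \cite{QWa}. Each move or event is upward for some direction, unless it involves an antiparallel tangency.

For $1$-labeled strands, use the maps of the functoriality theorem for tangles \cite{ETW}. On parallel tangencies they differ from those of Step 1 by a single scalar, since cubic tangencies relate the two types. Rescale all creations of crossings by this scalar, and all annihilations by its inverse, so that they agree.

For other labels, the map of an antiparallel tangency is unique up to a scalar. Moving the tangency across a vertex also changes it by a scalar, because the degree zero endomorphisms of the webs involved are scalars. Normalize it to agree with the map for the $1$-labeled cables when both edges are split completely. By naturality for digons (Step 1), it then agrees with it across complete mergings too. For a general vertex, cabling its three edges produces an upward web with $1$-labeled boundary. This web receives a nonzero upward foam from parallel strands, so the scalar is $1$ by Step 1. The remaining relations reduce to the $1$-labeled ones by opening digons, which is split injective. Thus the map of an isotopy depends only on its homotopy class.

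\emph{Step 3: foams.} To apply a foam supported in a small disk, move the other layer off the disk. We must check that the foam commutes with the passage of a strand across the disk. Foams are generated by isotopies, upward foams, cups, caps and saddles \cite{QRSW}. The claim holds for upward foams by Step 1, and for $1$-labeled cups and caps by \cite{ETW}. Other cups and caps are composites of these, as in Lemma \ref{lem:upward}. A saddle is the counit of an adjunction whose unit is a cup, so it is determined by that cup.

Local relations hold because they can be checked away from the other layer. In the twisted case, a term $\langle i\rangle$ of a crossing is rescaled by $u^{\pm i}$ when it passes the curve, so that the passage is a chain map.
\end{proof}

A crossing with an $N$-labeled edge has a single term, and $N$-labeled cups, caps and saddles are invertible. So superposition with an $N$-labeled curve or arc is an equivalence of foam categories. It preserves pure objects, up to equal homological and internal shifts. A point labeled $k$ next to an opposite point labeled $N$ can be traded, by an invertible web, for one labeled $N-k$. We call these operations \emph{adding a background}. They allow us to prescribe orientations without changing $h$.

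\subsection{Linear complexes}
In this subsection we assume that the categories are Krull--Schmidt, that indecomposable objects are shifts of pure ones, and that webs span $K_0$. This will be proved in each case before it is used. Let $\Mult_Z$ be the functor giving the graded multiplicity space of a pure object $Z$.

A term $X\langle j\rangle$ in homological degree $i$ has \emph{defect} $i-j$. For a complex $U$, bounded below, put
\[ \ps U=\sum t^{i-j}q^j[X], \]
summing over the terms of its minimal complex. This series records the homology of the complexes $\Mult_Z(U)$, and $t=-1$ gives the Euler characteristic. Write $U\in K^{\leq0}$ if no positive power of $t$ occurs. Following \cite{Q}, call $U$ \emph{linear} if only $t^0$ occurs. A linear complex has Euler characteristic with coefficients in $\N[q^{\pm1}]$.

For pure $X,Y$ put $X\circ Y=\ps{X*Y}$, and extend bilinearly. Inverting $q$ and $t$ exchanges $X\circ Y$ and $Y\circ X$, as one checks on webs by reflection. Adding a background above $X$ or below $Y$ does not affect the powers of $t$ that occur.

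A \emph{realization} of $U*U'$ is a filtered complex with pieces $U^i*U'^{j}$, whose connecting maps are given by Theorem \ref{thm:functor}. One exists whenever the differentials of each layer are supported away from the other.

\begin{lemma}\label{lem:ss}
If $V$ realizes $U*U'$, then $\ps V\leq\ps U\circ\ps{U'}$ coefficientwise. A monomial of maximal $t$-degree on the right survives in $\ps V$ if it comes from terms in the first homological degrees of the minimal complexes of $U$ and $U'$. The same holds for minimal $t$-degree and last homological degrees.
\end{lemma}

\begin{proof}
The $E_2$ page of the spectral sequence of $\Mult_Z(V)$ can be computed from the minimal complexes of $U$ and $U'$. Every differential raises the filtration degree, and raises the defect by one.
\end{proof}

\begin{lemma}\label{lem:triple}
Let $\beta$ be a web and let $X,Y$ be pure. There are spectral sequences as in Lemma \ref{lem:ss}, starting from $\ps{\beta*X}\circ Y$ and from $\ps\beta\circ(X\circ Y)$, whose last pages have the same series.
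\end{lemma}

\begin{proof}
For webs $W,W'$, filter the complex of the three-layer diagram $\beta*W*W'$ by the crossings between two adjacent layers. Each elementary step of a foam in $W$ or $W'$ induces a filtered map, with graded pieces given by Theorem \ref{thm:functor}. The only new step is the passage of a crossing across the third layer. There the maps of the resolutions commute with the differential up to homotopy, and the higher homotopies exist because there are no local maps of negative homological degree.

So the pages from $E_2$ on are bifunctors in $(W,W')$, and can be evaluated on $(X,Y)$. The last pages for the two filtrations have equal dimensions on webs. They have equal dimensions on $(X,Y)$ because webs span $K_0$.
\end{proof}

\section{Surfaces with boundary}\label{sec:boundary}

\subsection{Cells}
Consider a cut $c$ for which $A$ and $M$ are mixed, with the skein modules as Grothendieck groups. Fix $h_0\geq0$. An object is \emph{low} if it is a sum of summands of objects that cross a copy of $c$ in a sequence $s$ with $h(s)<h_0$. A sequence is \emph{tight} if $h(s)=h_0$. For tight $s$, let $J_s$ be the category of unshifted objects and degree zero maps of $A(s,s)$, modulo low objects. We will use the following property.

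\begin{itemize}
\item[(J)] The category $J_s$ is closed under products and equivalent to $\Rep(L)$, where $L$ is a product of general linear groups. For each pure $z$, the objects $jz$ with $j\in J_s$ have bounded amplitude modulo low objects.
\end{itemize}

For arcs, (J) holds with $L$ trivial. Indeed, let $V_s$ be the representation attached to $s$, and $\lambda$ its highest weight. Then $h(s)=\langle\lambda,2\rho\rangle$. The constituent $V_\lambda$ occurs once, and every other one occurs in some $V_{s'}$ with $h(s')<h(s)$.

\begin{lemma}\label{lem:cells}
Assume (J). Let $s$ be tight. Let $a\in A(t,s)$, $z$ and $m$ be pure, where $z$ and $m$ have left boundaries $s$ and $t$. Modulo low objects (on the left side, or on both sides):
\begin{enumerate}
\item $az$ is unshifted, and $a^*m$ has amplitude at most $k=(h(t)-h_0)/2$;
\item $a=a_0j$, where $j\in J_s$ and $a_0$ sends pure objects to pure objects. If $t$ is tight, $a_0$ is invertible.
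\end{enumerate}
\end{lemma}

\begin{proof}
Let $d$ be the largest amplitude of an object $jz$. For a $j$ attaining it, $\Hom^{-2d}(z,j^*jz)\neq0$. So $2d\leq d$ and $d=0$. In the same way each $aj$ is unshifted. By \eqref{eq:adj}, $a^*a$ has amplitude at most $k$. Then so does $a^*az$, and therefore $\End^{<0}(az)=0$. Another use of \eqref{eq:adj} bounds the amplitude of $a^*m$.

Consider the internal endomorphism algebra of $a$ for the right action of $\Rep(L)$. It is the part of $a^*a$ with shift $k$, so it is finite-dimensional. It is semisimple, $L$ is connected, and its invariants are scalars. Hence it is a matrix algebra $\End(j)$. The projective representation $j$ lifts to $L$. So $a=a_0j$, where $a_0$ has trivial internal endomorphisms, and $\End^0(a_0z)=\K$. If $k=0$, then $a_0^*a_0=1$ and $a_0a_0^*=1\oplus y$ with $ya_0=0$, whence $y=0$.
\end{proof}

We need one more property, which is automatic for arcs.

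\begin{itemize}
\item[(F)] For tight $s$, the pure objects of $M(s,s)$ modulo low ones are the $jz_0j'$. Here $z_0$ runs over a set of generators, and the simple objects $j,j'$ are unique up to moving a power of $\det$ from one side to the other.
\end{itemize}

We call the objects $z_0j$ \emph{reduced}.

\begin{proposition}\label{prop:glue}
Assume (J) and (F), and that the glued category is Krull--Schmidt.
\begin{enumerate}
\item For reduced $z$, the object $\Tr(z)$ has exactly one indecomposable summand that is not low. This summand is pure. As $h_0$ varies, these are all the indecomposable objects up to shift. We call $h_0$ their \emph{width}.
\item The Grothendieck group of the glued category is the skein module.
\item If $m\in M(t,t)$ is pure, the summands of $\Tr(m)$ of width $h_0$ have shifts of absolute value at most $(h(t)-h_0)/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
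By Lemma \ref{lem:cells}(2), two tight sequences are either equivalent modulo low objects or joined only by low objects. Keep one in each class. Modulo low objects, maps $\Tr(z)\to\Tr(z')$ have nonnegative degree, and those of degree zero form $\bigoplus_j\Hom^0(jz,z'j)$. For reduced $z,z'$, property (F) shows that this vanishes unless $z\cong z'$. In that case it has one isomorphism for each power of $\det$. Moreover, $\Tr(jz_0j')=\Tr(z_0j'j)$. This proves (1); self-duality follows from uniqueness.

Take a pure object of $M$, and let $h_0$ be the least value of $h$ through which it factors on the left. By Lemma \ref{lem:cells}(2) it is a product $a_0z$ modulo low objects. By induction, classes of low objects are combinations of products through low sequences. So the glued skein module is spanned by reduced objects. These map unitriangularly to the basis given by (1), which proves (2).

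For (3), a map $\Tr(z)\to\Tr(m)$ comes from maps $az\to ma$, and Lemma \ref{lem:cells}(1) bounds their degrees.
\end{proof}

For arcs the Krull--Schmidt property is clear. Each $A(s,t)$ has finitely many pure objects, so all morphism spaces on a surface with boundary are finite-dimensional.

\subsection{Character sheaves}
Every connected surface with boundary is a rectangle with bands joining its top side to its bottom side. Indeed one band gives an annulus, two exchanged bands give a one-holed torus, and juxtaposition gives boundary connected sums. Call \emph{standard} a system of arcs cutting some of these bands. For an upward sequence $s$ on such a system, let $\Delta_s$ be the complex of the positive half twist on each arc.

\begin{theorem}\label{thm:mixed}
The category of a surface with boundary is mixed. For a standard system of arcs, the functor $m\mapsto\Tr(\Delta_sm)$ preserves $K^{\leq0}$.
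\end{theorem}

The sheaves in the proof are parabolic character sheaves \cite{Lu2}. See \cite{HL} for a comparison of this kind, and \cite{BFO} for a related exactness property of the half twist.

\begin{proof}
Cut all the bands. After adding a background, any given finite set of objects has upward boundary on the rectangle. By Lemma \ref{lem:upward}, their category is then a quotient of the horizontal trace of singular Soergel bimodules. We work in the latter.

Let $n$ be the total label in the rectangle and $n_i$ the total label in the $i$-th band. Put $G=\prod\GL_{n_i}$. The bottom and top sides define parabolic subgroups of $\GL_n$, with one block for each band and each marked point. Both surject onto $G$. Let $K_0,K_1$ be the kernels, and let
\[ \cY=[K_1\backslash\GL_n/K_0], \]
a stack with an action of $G\times G$. A sequence $s$ on the bands defines a parabolic subgroup $P_s\subset G$. The bimodules for the rectangle are the semisimple complexes on $[\cY/P_s\times P_t]$. Those for the collar are the semisimple complexes on $\cH=[P_t\backslash G/P_s]$. Morphisms are $\Ext$ groups. We regard these complexes as Hodge modules of weight zero \cite{Tub}, so that each such $\Ext^d$ is pure of weight $d$.

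Let $\tr$ be smooth pullback followed by projective pushforward along
\[ [\cY/P_s\times P_s]\longleftarrow[\cY/P_s]\longrightarrow[\cY/G], \]
normalized to commute with Verdier duality $\DD$. The base change isomorphisms $\tr(am)\cong\tr(ma)$ make it a functor on the horizontal trace. We claim that it induces isomorphisms onto the lowest weight parts:
\begin{equation}\label{eq:weight}
\Hom^d(\Tr m,\Tr m')\cong W_d\Ext^d(\tr m,\tr m').
\end{equation}

The stacks carrying $m$ and $m'$ have a fiber product over $[\cY/G\times G]$, which maps to $\cH\times\cH$. Pushing forward the sheaf of morphisms from $m$ to $m'$ gives a complex $\mathcal K$ with
\[ \Ext(a\boxtimes\DD b,\mathcal K)=\Ext(am,m'b). \]
If $\iota$ is the diagonal of $\cH$, base change gives $\Ext(\tr m,\tr m')=\Ext(\iota_!\Q,\mathcal K)$.

The object $\iota_!\Q$ has weights at most zero. So it has a weight complex $\mathcal W_0\to\mathcal W_1\to\cdots$, whose terms are sums of shifts of objects $a\boxtimes\DD b$. The groups $\Ext(\mathcal W_i,\mathcal K)$ are pure. The weight spectral sequence therefore identifies the right side of \eqref{eq:weight} with the cokernel of
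\[ \Ext^d(\mathcal W_1,\mathcal K)\to\Ext^d(\mathcal W_0,\mathcal K). \]
This cokernel is a right exact functor of the bimodule $(a,b)\mapsto\Ext(a\boxtimes\DD b,\mathcal K)$. The same is true of the coend \eqref{eq:trace}. On a projective bimodule, that is, with $b'\boxtimes\DD a'$ in place of $\mathcal K$, both functors give $\Ext(a',b')$. So they agree, by the map that the identities of the objects $a$ induce. This is the map induced by $\tr$, and \eqref{eq:weight} follows.

By the decomposition theorem, $\tr m$ is a sum of shifted simple perverse sheaves with pure multiplicity spaces. So the projections onto its summands lie in the lowest weight part. By \eqref{eq:weight}, the indecomposable objects are these sheaves, and their morphisms have the required degrees. A pure object occurs once in some $\Tr(z)$, by Proposition \ref{prop:glue}. Relative hard Lefschetz then puts it in perverse degree zero. Hence the category is mixed.

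The complex $\Delta_s$ is the weight complex of the $*$-extension from the open stratum of $\cH$, which parametrizes opposite parabolic subgroups $P,P'$ \cite{WW}. So for perverse $m$, the complex $\Tr(\Delta_sm)$ is the weight complex of the $*$-pushforward of a perverse sheaf along
\[ [\cY/P\cap P']\longrightarrow[\cY/G]. \]
This map is affine, because $P\cap P'$ is reductive. By Artin vanishing the pushforward lies in nonpositive perverse degrees. Perverse degree is the defect in the minimal weight complex, so $\Tr(\Delta_sm)\in K^{\leq0}$. If only some bands are cut, apply the same argument to their factors of $G$, after dividing $\cY$ by the others.
\end{proof}

Modulo low objects, $\Delta_s$ is its first term, which is therefore invertible. Proposition \ref{prop:glue} now gives the following.

\begin{corollary}\label{cor:standard}
Fix a standard system of arcs and a pure object $X$. After adding a background, there is a pure $m$ such that $X$ occurs with defect zero in the first homological degree of $\Tr(\Delta_sm)\in K^{\leq0}$. All the other terms have smaller width.
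\end{corollary}

\subsection{Linearity}

\begin{theorem}\label{thm:boundary}
On a surface with boundary, $X*Y$ is linear for all pure $X,Y$, whatever the relative position of their boundary points.
\end{theorem}

\begin{proof}
In a disk, add backgrounds so that all points with labels less than $N$ lie on the top side. The disjoint unions $X\sqcup Y$ and $Y\sqcup X$ are pure. The complex $X*Y$ is obtained from the first by a positive braid, and from the second by a negative braid. Positive crossings preserve $K^{\leq0}$ by Artin vanishing, and negative crossings satisfy the reflected statement. So $X*Y$ is linear.

In general, cut all the bands and induct on the sum of the widths. Let $U=\Tr(\Delta_sm)$ and $U'=\Tr(\Delta_{s'}m')$ be given by Corollary \ref{cor:standard}. Superpose them so that in each band the two half twists stand side by side, followed by a positive crossing of the two bundles. This realization of $U*U'$ is $\Tr(\Delta_{ss'}(m*m'))$. It lies in $K^{\leq0}$, by the disk case and Theorem \ref{thm:mixed}.

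By induction, only $X\circ Y$ can contribute positive powers of $t$ to $\ps U\circ\ps{U'}$. The highest one would survive by Lemma \ref{lem:ss}, so there are none. The same holds for $Y\circ X$, and reflection excludes negative powers.
\end{proof}

These results persist when the surface is twisted with a transcendental parameter $u'$. Morphism spaces are finitely generated over $\C[[u'-1]]$. So idempotents lift, and Nakayama's lemma bounds the morphisms of degree at most zero. The lifts of pure objects stay nonzero over the fraction field, by Proposition \ref{prop:glue}. Thus the twisted category is mixed, with the same basis of the skein module. Gaussian elimination also lifts, so complexes in $K^{\leq0}$ at $u'=1$ remain in $K^{\leq0}$. We use this below without further comment.

\section{The annulus}

Now let $c$ be a closed curve with untwisted collar, and suppose that each piece of the cut surface has at least two boundary circles. For a sequence $s$ on $c$, let $\lambda=(\lambda_1\geq\dots\geq\lambda_N)$ be the highest weight of $V_s$. A $k$-labeled strand contributes $(1^k,0^{N-k})$ if the oriented core crosses over it positively, and $(0^{N-k},(-1)^k)$ otherwise.

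\begin{theorem}\label{thm:J}
Property (J) holds, with $L\subset\GL_N$ the centralizer of $\lambda$. Let $V_b$ be the summands of the vector representation, indexed by the blocks $b$ of $L$. Modulo low objects, the core placed over $1_s$ is a linear complex with terms $V_b$ in degrees $-\lambda_i$, for $i\in b$. The reversed core has terms $V_b^*$ in degrees $\lambda_i$.
\end{theorem}

\begin{proof}
We may assume that $s$ is upward and decreasing, contains the label $N$, and has total label $n\geq3$.

\emph{Step 1: the affine Hecke algebra.} The relations of the extended affine Hecke category of $\GL_n$ are local \cite{EW,MT}, so this category maps to annular foams. Let $W_s$ be the Young subgroup of $s$, with longest element $w_s$. If $w$ is longest in $W_swW_s$, the Kazhdan--Lusztig element $C_w$ is obtained by completely splitting the boundary of a class $x_w\in K_0(A(s,s))\otimes\Q(q)$.

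The $x_w$ span. Indeed, webs are combinations of affine braids with essential circles on top, and such a circle becomes an upward spiral once it is merged with the $N$-labeled strand.

A standard basis element $H_w$ is a superposition of $n$ simple arcs: draw them straight and stack them by slope. So it is the class of a linear complex, by Theorem \ref{thm:boundary} and Lemma \ref{lem:ss}. With negative crossings, this complex lies in nonnegative degrees. Now $C_w\in H_w+\sum_yq\Z[q]H_y$ is bar-invariant, so it is an integer combination of pure objects. So is $x_w$, since splitting sends distinct pure objects to distinct pure objects.

We recall three facts about cells in affine type $A$ \cite{Lu1,Shi,Xi}.
\begin{itemize}
\item Every two-sided cell contains some $w_{s'}$. Its $\mathbf a$-value is $\sum\binom{k'_i}2$, and $\mathbf a$ increases strictly on passing to a lower cell.
\item Structure constants within a cell have degree at most $\mathbf a$.
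\item For the left cell $\Gamma$ of $w_s$, the asymptotic ring of $\Gamma\cap\Gamma^{-1}$ is the representation ring of a product of general linear groups. Its rank is the largest label of $s$.
\end{itemize}
By the first fact, $x_w$ is low unless $w\in\Gamma\cap\Gamma^{-1}$. By the second, the remaining $x_w$ multiply as in the asymptotic ring, since we divide by the Poincar\'e polynomial of $W_s$. These products do not involve $q$. Hence $J_s$ is closed under products. By the third fact, $K_0(J_s)\otimes\C(q)$ is a quotient of a domain of dimension $N$.

\emph{Step 2: a character.} Let $T$ be the diagonal torus of $\GL_N$. Cutting an annular web $a$ along a radial arc gives an intertwiner $\tilde a\colon V_t\otimes V_s\to V_s\otimes V_t$. With $v_\lambda$ the highest weight vector of $V_s$, put
\[ \sigma(a)(\tau)=\trace_{V_t}\bigl(\tau\,\langle v_\lambda^*,\tilde a\,v_\lambda\rangle\bigr),\qquad\tau\in T. \]
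The weight space of $\lambda$ is a line, so $\sigma$ is multiplicative. It kills low objects. Its values are invariant under the Weyl group of $L$, because $v_\lambda$ spans a module for the quantum Levi subalgebra.

By triangularity of the $R$-matrix, a $k$-labeled core placed above $1_s$ has character $e_k(\tau_iq^{-\lambda_i})$. Placed below, it has character $e_k(\tau_iq^{\lambda_i})$. The image of $\sigma$ thus has dimension $N$. By Step 1, $\sigma$ is injective on $K_0(J_s)\otimes\C(q)$.

\emph{Step 3: a central functor.} By annular evaluation \cite{QR2,GW} and Lemma \ref{lem:upward}, the unshifted objects of $A(\emptyset,\emptyset)$ form the monoidal category $\Rep(\GL_N)$. Passing one object over another is a braiding on it. By Schur's lemma, naturality and the braid relation, this braiding is the flip times a bicharacter of the winding numbers.

For $V\in\Rep(\GL_N)$, let $F(V)$ be the minimal complex of $V*1_s$ modulo low objects. It is linear, and we regard it as a graded object of $J_s$. The functor $F$ is monoidal. The isotopies
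\[ (V*1_s)a\simeq V*a\simeq a(V*1_s) \]
give half-braidings, natural and multiplicative in $V$ and $a$.

For $a=F(V')$, this half-braiding is the image under $F$ of the braiding. It suffices to see this for positively oriented circles. Near $s$ the isotopy is then an upward move of three layers, so its map is canonical. As in Lemma \ref{lem:triple}, this map is filtered for the degree of $F(V')$, and its graded part is the half-braiding. Passing $V$ under $V'$ gives the same map up to a scalar, so it is also filtered for the degree of $F(V)$. It preserves the total degree, and so it equals its graded part. After rescaling the half-braidings by the bicharacter, $F$ is a central functor.

We now apply \cite[Proposition 1]{Bez}. It concerns an exact central functor from $\Rep(G)$ to an abelian monoidal category with exact product, $\End(1)=\K$ and finite-dimensional morphism spaces, over an uncountable algebraically closed field. If every object is a subquotient of an object in the image, the functor is restriction to a subgroup. So the summands of the $F(V)$ form a category $\Rep(H)$, with $H\subset\GL_N$ reductive.

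\emph{Step 4: the group.} By Step 2, the complexified representation ring of $H$ is a domain containing that of $\GL_N$. So $H$ is connected of rank $N$, and is therefore a block Levi subgroup. The graded summands $V_b$ of the vector representation have characters $\sum_{i\in b}\tau_iq^{-\lambda_i}$.

Let $d_b$ be the degree of $V_b$. By reflection, the core placed below has class $\sum_b q^{-2d_b}[V_b]$. Comparing characters gives $d_b=-\lambda_i$ for $i\in b$. Weyl group invariance of $\sigma(V_b)$ then gives $H=L$. The characters of the simple $L$-modules are thus a basis of the image of $\sigma$. Hence forgetting the grading is an equivalence $\Rep(L)\to J_s$.

\emph{Step 5: boundedness.} Cut the surface down to a collar by arcs ending on other boundary circles. Then $z$ is a summand of $\Tr(\tilde z)$, with $\tilde z$ annular. The degrees of $\End(j\tilde z)\cong\Hom(j^*j,\tilde z\tilde z^*)$ are bounded below independently of $j$. Now apply Proposition \ref{prop:glue}(3) to the arcs.
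\end{proof}

There is no half twist on a circle. Its role is played by a projector, constructed as in \cite{Hog}.

\begin{lemma}\label{lem:proj}
For tight $s$, there is a complex $\Pi=(1_s\to\Pi^1\to\Pi^2\to\cdots)$, with all $\Pi^i$ low, that has the following property. If $m$ and $x$ are pure objects on two surfaces with two boundary circles each, glued along $s$, then $m\Pi x\in K^{\leq0}$.
\end{lemma}

\begin{proof}
By Step 1 above, $K_0(A(s,s))\otimes\Q(q)$ is noetherian. So there are finitely many $a_i\in A(s,s_i)$, with $h(s_i)<h_0$, such that every indecomposable low object is a summand of some $a_ib$. Let $e=\bigoplus a_ia_i^*$, shifted so that the unit has degree zero. Let $\Pi$ be the cobar complex $1\to e\to e^2\to\cdots$. The map $a_i^*\to a_i^*e$ splits, so $a_i^*\Pi$ is contractible. Hence $\Hom(\Pi,y)$ is acyclic for low $y$.

Suppose first that $m$ and $x$ are annular. By adjunction, $\Hom(m\Pi x,y)$ is acyclic for low $y$. The terms of $m\Pi x$ that are not low have defect zero, by Lemma \ref{lem:cells}. Suppose its minimal complex had a term of positive defect, and take such a term $y$ in the first possible degree. The differentials into $y$ have degree at most zero, so they vanish. The projection onto $y$ is then a chain map, and it is not null-homotopic. This is a contradiction.

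In general, present the glued surface by a rectangle with a middle band whose core is the gluing curve. The other bands lie to its left or right, and cutting them leaves an annulus. Replace $m$ and $x$ by the complexes of Corollary \ref{cor:standard} for these bands. The result lies in $K^{\leq0}$, by the annular case and Theorem \ref{thm:mixed}. Each of $m$ and $x$ is the quotient of its complex by a subcomplex in $K^{\leq0}$ of smaller width. Induction on the widths finishes the proof.
\end{proof}

\section{Closed surfaces}

Let $\Sigma$ be closed of genus at least two. Choose disjoint curves $\gamma,\gamma'$ with connected complement. Let $\cC(\Sigma)$ be the category twisted along them, with algebraically independent parameters $u,u'$. Let $S$ be $\Sigma$ cut along $\gamma$; it has genus $g\geq1$. Its categories $M(s,t)$ are defined over the algebraic closure $\Bbbk$ of $\C(u')$.

\subsection{Finiteness}
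For a pure annular object $a$, let $w(a)$ be its width along a fixed radial arc. There are finitely many pure objects with given boundary, width and winding number. The next lemma is where the torus is excluded.

\begin{lemma}\label{lem:contract}
Fix objects $z,m$ of $M$ and a degree $d$. There is a constant $C$ with the following property. For pure annular $a,b$, every $\varphi\in\Hom^d(az,mb)$ is a sum of maps $\varphi'\circ(\theta z)$, where $\theta\colon a\to a'$, the object $a'$ is pure, and $w(a')\leq w(b)/5+C$.
\end{lemma}

\begin{proof}
Below, $C$ denotes constants independent of $a$ and $b$. Replace $b$ by $\Tr(\tilde b)$, where $\tilde b$ is pure in a rectangle and the bundle $t$ running around the annulus has $h(t)=w(b)$.

Choose $2g$ arcs with ends on the right boundary of $S$ that cut it into an annulus. Let $\tilde z,\tilde m$ be the resulting annular objects. The bundle $t$ crosses each arc twice, while $az$ and $m$ cross it in fixed sequences. We may assume that $\varphi$ meets the wall over each arc in a pure object.

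The $4g$ copies of these objects, together with $\tilde b$, are joined cyclically by $4g+1$ copies of $t$. They form an annular object $R$ whose boundary is independent of $a$ and $b$. After bending, $\varphi$ is a map $a\tilde z\to\tilde mR$. Bending removes $4g$ copies of $t$ from the boundary, so this map has degree at most $C-2g\,h(t)$.

Let $R'$ be a pure summand of $R$, of total width $H$ along the $4g+1$ radial arcs. By Proposition \ref{prop:glue}(3), its shift is at most $((4g+1)h(t)-H)/2$. So the component $a\tilde z\to\tilde mR'$ has degree at most $C+(h(t)-H)/2$.

Gluing a fixed annular web to a pure object has bounded amplitude. Indeed splits and cups preserve purity, and merges and caps are their adjoints. So a nonzero component has degree at least $-C$, which gives $H\leq h(t)+C$. Taking the thinnest of the radial arcs, we get
\[ w(R')\leq\frac{h(t)}{4g+1}+C. \]
By adjunction, the component factors through a map $a\to\tilde mR'\tilde z^*$. Take for $a'$ the pure summands of the target.
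\end{proof}

Morphisms of $\cC(\Sigma)$ have a second grading, the \emph{flux} through a vertical segment. For the class of $f\colon am\to m'a$, it is the winding number of $a$. We split only idempotents of flux zero, and we identify objects related by a homogeneous isomorphism of any flux.

\begin{proposition}\label{prop:finite}
The morphism spaces of $\cC(\Sigma)$ are finite-dimensional in each degree and flux, and (F) holds. Hence the pure objects of $\cC(\Sigma)$ form a basis of $\Sk(\Sigma)$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:contract} with $b=a$. By \eqref{eq:trace}, a class represented on an object $a$ of large width is a sum of classes on objects of smaller width. This gives finiteness, and hence the Krull--Schmidt property.

Let $z$ be pure with tight boundary, and suppose that $\Hom^0(jz,zj')\neq0$ modulo low objects. In Lemma \ref{lem:contract}, both $\theta$ and $\varphi'$ then have nonnegative degree, so some $\theta$ is an isomorphism. Thus $w(j)\leq w(j')/5+C$, and symmetrically. So both widths are bounded. The winding numbers of $j$ and $j'$ are equal, for homological reasons.

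Consider the internal endomorphism algebra of $z$ for $\Rep(L\times L)$. Its part of winding number zero is finite-dimensional. As in Lemma \ref{lem:cells}, we can write $z=jz_0j'$ so that for $z_0$ this part is trivial. Then $Yz_0$ is simple for every simple $Y\in\Rep(L\times L)$.

If $Yz_0\cong z_0$, then $Y^*Yz_0$ is simple, so $Y$ is a character. These characters form a group, which embeds in $\Z$ by the winding number. It contains $\det\boxtimes\det^{-1}$, since the $N$-labeled boundary circles of $S$ are isomorphic. This character is primitive, so it generates the group. This proves (F), and Proposition \ref{prop:glue} applies.
\end{proof}

For pure $Z$, the algebra $\End(Z)$ modulo its graded radical is $\K[D^{\pm1}]$, with $D$ of flux $N$. We define $\Mult_Z$ by setting $D=1$.

\subsection{A trace formula}
Fix a pure object $Z$, given by a reduced object $z\in M(s_0,s_0)$, and put $h_0=h(s_0)$. Let $S_n$ be a chain of $n$ copies of $S$, with $S_0$ an annulus. Let $\cS_n(s)$ be its category with boundary $(s,s_0)$, modulo the objects that are low at one of the $n+1$ copies of $\gamma$. It is mixed.

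By (F), $\Hom^0(jz,z)=0$ for simple $j\neq1$. So by \eqref{eq:coend} and Lemma \ref{lem:cells}, the functor $x\mapsto xz$ from $\cS_n(s)$ to $\cS_{n+1}(s)$ sends distinct pure objects to distinct pure objects. Let $\cS(s)$ be the colimit. Its objects live on half of the infinite cyclic cover and end with $zzz\cdots$. Each $m\in M(s,s)$ acts on it by $x\mapsto mx$.

Fix an arc across $S$. The \emph{winding number} of $x\in\cS_n(s)$ is its algebraic intersection with the concatenated arc, minus that of $z^n$.

\begin{theorem}\label{thm:trace}
The space $\Mult_Z(\Tr m)$ has a lattice over the local ring $\Bbbk[u]_{(u)}$, functorial in $m\in M(s,s)$, whose reduction modulo $u$ is
\[ \bigoplus_x\Mult_x(mx). \]
The sum runs over the pure objects of $\cS(s)$ with winding number in $\{0,\dots,N-1\}$.
\end{theorem}

\begin{proof}
\emph{Step 1: a pairing.} Let $\overline{\Hom}_n$ be the quotient of the morphisms of $\cS_n(s)$ by the ideal spanned by composites $x\to x'j\to x'$, in which the second map comes from a map $j\to1$ of positive degree. These composites have positive degree when $x,x'$ are pure.

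Let $\varepsilon\colon\Hom(jz,z)\to\Bbbk$ take the degree zero component. Applying it to the second factor of \eqref{eq:coend} defines
\[ E\colon\overline{\Hom}_{n+1}(xz,x'z)\to\overline{\Hom}_n(x,x'). \]
This map commutes with gluing on the left, and with composition by morphisms of $\cS_n(s)$. For $f\colon xz\to mx$ and $g\colon mx'\to x'z$, put
\[ \langle f,g\rangle=\trace\Bigl(k\mapsto u^{\deg k}E\bigl(g\circ(mk)\circ f\bigr)\ \Bigm|\ \overline{\Hom}_n(x,x')\Bigr). \]

Write $\Lambda(k)=g\circ(mk)\circ f$. The operator at stage $n$ is $E\Lambda$, and the one at stage $n+1$ is $\Lambda E$. So the pairing does not depend on $n$. Cyclicity of the trace also gives
\begin{equation}\label{eq:cyclic}
\langle\psi\circ\theta,g\rangle=u^{\deg\theta}\langle(m\theta)\circ\psi,g\rangle\qquad(\theta\colon x\to y,\ \psi\colon y\to mx\text{ in }\cS(s)),
\end{equation}
and there is a similar identity in $g$.

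\emph{Step 2: stage zero.} Let $x=a$ and $x'=b$ be annular, with the same winding number. Then $f$ defines a map $\Tr z\to\Tr m$. The mate $b^*m\to zb^*$ of $g$ defines a map back. Their composite is the class of a map $\chi\colon(b^*a)z\to z(b^*a)$.

Decompose $b^*a$ modulo low objects, and apply \eqref{eq:trace}. By (F), only the summands that are shifts of $1$ contribute to $\End(Z)$ modulo the radical. Their contribution is the trace, weighted by $u^{\deg p}$, of the operator $p\mapsto E((zp)\circ\chi)$ on $\Hom(b^*a,1)$ modulo the radical. Adjunction identifies this space with $\overline{\Hom}_0(a,b)$, and this operator with $E\Lambda$.

Thus, up to a fixed power of $u$, our pairing at stage zero is the composition pairing. The quotient of the span of the maps $f$ by its kernel is $\Mult_Z(\Tr m)$, when the winding number runs from $0$ to $N-1$.

\emph{Step 3: reduction to stage zero.} Let $f$ be defined at stage $n\geq1$. By \eqref{eq:cyclic} we may assume that $x=yw$, with $y$ on the first copy of $S$. Cut $f\colon y(wz)\to m(yw)$ after that copy. By \eqref{eq:coend}, it is a sum of maps
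\[ (mf_2)\circ(f_1wz),\qquad f_1\colon y\to ma,\quad f_2\colon(aw)z\to yw. \]
By \eqref{eq:cyclic}, such a map pairs like a multiple of
\[ (f_1w)\circ f_2\colon(aw)z\to m(aw), \]
which is defined at stage $n-1$. The same argument applies to $g$. So the span of the maps $f$ at all stages, modulo the kernel of the pairing, is still $\Mult_Z(\Tr m)$.

\emph{Step 4: the lattice.} For pure $x,x'$, the space $\overline{\Hom}_n(x,x')$ is nonnegatively graded, with degree zero part $\delta_{xx'}\Bbbk$. So $\langle f,g\rangle\in\Bbbk[u]$, and
\begin{equation}\label{eq:leading}
\langle f,g\rangle\equiv\delta_{xx'}\,(g\circ f)_0\pmod u,
\end{equation}
where $(g\circ f)_0$ is the degree zero component.

Let $\mathcal L$ be the span over $\Bbbk[u]_{(u)}$ of the classes of maps $f$ with $x$ pure. It spans the finite-dimensional space $\Mult_Z(\Tr m)$ and has integral pairings, so it is a lattice. It is functorial in $m$.

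If $f$ factors through a map of positive degree from $x$ to a pure object, its class lies in $u\mathcal L$ by \eqref{eq:cyclic}. So $\bigoplus_x\Mult_x(mx)$ surjects onto $\mathcal L/u\mathcal L$. This map is injective by \eqref{eq:leading}.
\end{proof}

Homology can only grow under reduction modulo $u$. This gives the first of two consequences.

\begin{corollary}\label{cor:transfer}
Let $U$ be a complex in $M(s,s)$, bounded below. If $Ux\in K^{\leq0}$ for every $n$ and every pure $x$ on $S_n$, then $\Tr(U)\in K^{\leq0}$.
\end{corollary}

\begin{corollary}\label{cor:basis}
The basis $\BB$ of $\Sk(\Sigma)$ formed by the pure objects does not depend on $(\gamma,\gamma')$. It satisfies parts (1) and (2) of Theorem \ref{thm:main}.
\end{corollary}

\begin{proof}
The classes $[\Tr z]$ of reduced objects are unitriangular in $\BB$. By Theorem \ref{thm:trace}, the transition matrix is determined by the bases of the surfaces $S_n$, which do not depend on the twist. So $\BB$ depends only on $\gamma$. By symmetry, it also depends only on $\gamma'$.

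Any two nonseparating curves are joined by a chain in which consecutive curves are disjoint and have connected complement \cite{Har}. So $\BB$ is independent of all choices, and hence invariant under the mapping class group. Its elements are bar-invariant because pure objects are self-dual. Part (2) holds because a web is a direct sum of shifted pure objects.
\end{proof}

\section{Positivity of skein algebras}

\subsection{A factor that misses a curve}

\begin{proposition}\label{prop:flat}
Let $T$ be a pure object without boundary points on $\Sigma$ cut along $\gamma$, or on $\Sigma$ cut along $\gamma'$. Then $T*X$ is linear for every pure object $X$ of $\cC(\Sigma)$.
\end{proposition}

\begin{proof}
By symmetry we may cut along $\gamma$. Let $X$ be given by the reduced object $m$, and let $\Pi$ be the projector for its boundary. For pure $x$ on $S_n$, Lemma \ref{lem:proj} gives $m\Pi x\in K^{\leq0}$.

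The surface $S_{n+1}$ is obtained from $S$ by attaching bands. A closed web in a rectangle is a sum of shifts of the empty web, so attaching bands is fully faithful. Hence $T$ is pure on $S_{n+1}$. By Theorem \ref{thm:boundary} and Lemma \ref{lem:ss}, $(T*m)\Pi x\in K^{\leq0}$.

By Corollary \ref{cor:transfer}, both $U=\Tr(m\Pi)$ and the realization $\Tr((T*m)\Pi)$ of $T*U$ lie in $K^{\leq0}$. The object $X$ occurs in the first degree of $U$, with defect zero, and all other terms have smaller width. By induction on the width and Lemma \ref{lem:ss}, $T*X\in K^{\leq0}$. The same proof applies to $X*T$, and reflection concludes.
\end{proof}

\subsection{Descent along simple curves}
Let $c$ be an oriented nonseparating curve with label $1$, and $\bar c$ its reverse. Write $c\cdot X$ for the algebraic intersection number, weighted by labels. A nonseparating curve in a surface with boundary is pure, since the surface is obtained from its collar by attaching bands. So by Proposition \ref{prop:flat} and Corollary \ref{cor:basis}, the product $cX$ is positive for all $X\in\BB$. Define
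\[ \ell_c(X)=-(\text{lowest power of $q$ in }cX),\qquad\kappa_c(X)=N\ell_c(X)-c\cdot X. \]
The extreme terms of $cX$ are higher rank analogs of the fractional Dehn twists used in \cite{ASS}.

\begin{lemma}\label{lem:length}
Let $X\in\BB$.
\begin{enumerate}
\item We have $\kappa_c(X)\geq0$, and the width of $X$ along $\gamma$ is at most $N\kappa_\gamma(X)$.
\item Let $c'$ meet $c$ once, and let $Y$ occur in $c'X$. Then $\ell_c(Y)\leq\ell_c(X)+1$. If $c\cdot c'=-1$, then $\ell_c(Y)\leq\ell_c(X)$.
\item There is an $X'$ in the lowest degree of $cX$ such that $X$ occurs in the highest degree of $\bar cX'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By invariance we may take $c=\gamma$. Suppose that $Y$ occurs in a web $W$ crossing $\gamma$ with weight $\lambda$. The complex $\gamma*W$ lies in homological degrees at least $-\lambda_1$, and $\bar\gamma*W$ lies in degrees at most $\lambda_1$. By linearity, the same bounds hold for the powers of $q$ in $\gamma Y$ and $\bar\gamma Y$.

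Now let $X$ be given by a reduced object $z$, with boundary of weight $\lambda$. Let $V_1$ be the first block of the vector representation. By Theorem \ref{thm:J}, the part of $\gamma X$ of degree $-\lambda_1$ is $\Tr(zV_1)$ modulo low objects. So $\ell_\gamma(X)=\lambda_1$, and $\kappa_\gamma(X)=\sum_i(\lambda_1-\lambda_i)$. This gives (1).

Part (2) follows from the first paragraph, since the resolutions of $c'*\Tr(z)$ cross $\gamma$ in one more strand.

For (3), note that $z$ is a summand of $zV_1V_1^*$. So it is a summand of $z'V_1^*$ for some reduced summand $z'$ of $zV_1$. Let $X'$ be given by $z'$. Then $X$ occurs in $\bar\gamma X'$ in degree $\lambda_1$, which is the highest possible.
\end{proof}

From now on write $\kappa=\kappa_\gamma$.

\begin{lemma}\label{lem:descent}
Suppose that $\kappa(X)>0$. There are a nonseparating curve $\beta$ disjoint from $\gamma'$, and an element $X'\in\BB$, such that:
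\begin{itemize}
\item $\kappa(X')<\kappa(X)$;
\item $X$ occurs in the highest degree of $\bar\beta X'$;
\item every $Y$ occurring in $\bar\beta X'$ has $\kappa(Y)\leq\kappa(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\beta_0$ disjoint from $\gamma'$ and meeting $\gamma$ once, with $\gamma\cdot\beta_0=1$. For $k\in\Z$, let $\beta_k$ be its image under the power of the Dehn twist along $\gamma$ that has homology class $\beta_0+k\gamma$. By \eqref{eq:skein},
\begin{equation}\label{eq:comm}
\gamma\beta_kX-\beta_k\gamma X=(q^{-1}-q)\,\beta_{k+1}X.
\end{equation}
Put $\ell=\ell_\gamma(X)$ and $\ell_k=\ell_{\beta_k}(X)$. Let $X'_k$ be given by Lemma \ref{lem:length}(3) for $\beta_k$. We have $\gamma\cdot X'_k=\gamma\cdot X+1$. So if $\ell_\gamma(X'_k)\leq\ell$ for some $k$, the pair $(\beta_k,X'_k)$ has the required properties, by Lemma \ref{lem:length}(2).

Otherwise $\ell_\gamma(X'_k)=\ell+1$ for all $k$. By positivity, $\gamma\beta_kX$ then has a term of degree $-\ell_k-\ell-1$. Since $\beta_k\cdot\gamma=-1$, Lemma \ref{lem:length}(2) shows that $\beta_k\gamma X$ lies in degrees at least $-\ell_k-\ell$. So \eqref{eq:comm} gives $\ell_{k+1}\geq\ell_k+\ell$ for all $k\in\Z$. For $k>0$ we obtain
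\[ 0\leq\kappa_{\beta_{-k}}(X)\leq\kappa_{\beta_0}(X)-k\,\kappa(X), \]
which is impossible for large $k$.
\end{proof}

\subsection{Positivity}

\begin{theorem}\label{thm:positivity}
For all pure objects $X,Y$ of $\cC(\Sigma)$, the complex $X*Y$ is linear. In particular, the structure constants of $\BB$ lie in $\N[q^{\pm1}]$.
\end{theorem}

\begin{proof}
By reflection, it suffices to show that $X\circ Y$ contains no negative power of $t$. We fix $Y$ and induct on $\kappa(X)$.

If $\kappa(X)=0$, then $X$ has width zero. After adding a background it is disjoint from $\gamma$, and Proposition \ref{prop:flat} applies.

Now let $\kappa_0>0$, and assume the claim for $\kappa<\kappa_0$. If $X$ and $Y$ are given by $m$ and $m'$, then $X*Y$ is a summand of $\Tr(m*m')$. By Theorem \ref{thm:boundary} and Proposition \ref{prop:glue}(3), its defects are bounded by half the sum of the widths. So by Lemma \ref{lem:length}(1), there is a least power $t^{-r}$ among all the $X\circ Y$ with $\kappa(X)\leq\kappa_0$.

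Suppose that $r>0$, and let $X$ attain it. Take $\beta$ and $X'$ as in Lemma \ref{lem:descent}. The complex $\bar\beta*X'$ is linear, $X$ occurs in its last homological degree, and all its terms have $\kappa\leq\kappa_0$. So $t^{-r}$ is the least power in $\ps{\bar\beta*X'}\circ Y$, and it survives to the last page by Lemma \ref{lem:ss}.

By Lemma \ref{lem:triple}, the power $t^{-r}$ then occurs in $\ps{\bar\beta}\circ(X'\circ Y)$. But $X'\circ Y$ has no negative power of $t$, by induction, and superposition with $\bar\beta$ creates none, by Proposition \ref{prop:flat}. This contradiction proves the theorem.
\end{proof}

Together with Corollary \ref{cor:basis}, this proves Theorem \ref{thm:main}.

To pass to $\mathfrak{sl}_N$, rescale the product of homogeneous elements $x,y$ by $q^{(x\cdot y)/N}$. An $N$-labeled curve times a web is then a web, the same one in either order. So $N$-labeled curves are central. The $\mathfrak{sl}_N$ skein algebra, in the sign convention where $N$-labeled edges are erased, is the quotient in which these curves equal $1$. For $N=2$ it is the Kauffman bracket skein algebra, with $A=q^{1/2}$.

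\begin{corollary}\label{cor:sl}
The $\mathfrak{sl}_N$ skein algebra of $\Sigma$ has a bar-invariant, mapping class group invariant basis whose structure constants lie in $\N[q^{\pm1/N}]$.
\end{corollary}

\begin{proof}
Adding a background is an equivalence that preserves pure objects. So for the rescaled product, the $N$-labeled curves generate a central group that permutes $\BB$. Its orbits form a basis of the quotient, and the structure constants of this basis are sums of rescaled structure constants of $\BB$.
\end{proof}

\end{document}
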